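\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\bra}[1]{\langle #1\rvert}
\newcommand{\braket}[2]{\langle #1\vert #2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\interp}[1]{\llbracket #1\rrbracket}
\newcommand{\SOP}{\mathbf{SOP}}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}

\title{Sums of Clifford Terms: a Square-Root Bound on Stabiliser Extent\\ and Near-Quadratic Lower Bounds for Dyadic Fragments}
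\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sum-Over-Paths terms of the Clifford fragment can be evaluated efficiently. A term of a universal fragment can therefore be evaluated by writing it as a linear combination of Clifford terms. The least number of summands is its stabiliser rank, and proving that this number must be large is a central open problem in classical simulation.

We prove that a unit vector of stabiliser rank $r$ has stabiliser extent at most $2^{O(\sqrt{r\log r})}$, whatever the number of qubits and the size of the coefficients. In particular its stabiliser fidelity is at least $2^{-O(\sqrt{r\log r})}$, where the previous bound was $2^{-O(r\log r)}$.

It follows that $n$ copies of any non-Clifford term need $\Omega(n^2/\log n)$ Clifford summands, even to reach an overlap of $2^{-cn}$ with the target. The previous bound in this regime was $\Omega(n/\log n)$.

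Finally, we show that the AND of $n$ bits is not a linear combination of fewer than $\Omega(n^2/\log n)$ quadratic phases, where only a linear bound was known. The same bound holds for threshold representations of an explicit cubic form, with unrestricted weights.
\end{abstract}

\section{Introduction}

The Sum-Over-Paths formalism \cite{Amy19} describes a linear map by an exponential sum, which can be simplified by rewriting. In the Clifford fragment this works as well as one could hope: terms reduce efficiently to unique normal forms \cite{Vil21}. Vilmart \cite{Vil24} gave complete rules for the Toffoli-Hadamard fragment and for all dyadic fragments. He also showed that these rules are not confluent and can make terms exponentially larger. Rewriting alone still evaluates some non-Clifford families in polynomial time \cite{AS25}. When it gets stuck, one has to split the term into a sum.

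Sums of terms, with arbitrary complex coefficients, can be formed inside the formalism \cite[Section 7]{Vil24}. This leads to a quantitative question about the distance between the Clifford fragment and the universal ones: \emph{how many Clifford terms does it take to add up to a given term?} The answer is the \emph{stabiliser rank} \cite{BSS16}. It governs the cost of a large family of simulation algorithms \cite{BG16,BBC19,KWV22}. For $n$ copies of the $T$ state there are decompositions with about $2^{0.396n}$ terms \cite{QPG21}, and the rank is expected to be exponential.

The known lower bounds are much smaller. After the bound $\Omega(\sqrt n)$ of \cite{BSS16}, linear or almost linear bounds were obtained in \cite{PSV22,Lab22,LS22}. Mehraban and Tahmasbi \cite{MT24} reached $\Omega(n^2/\operatorname{polylog} n)$ for the $T$ state, also for approximation with constant error. Their argument applies a counting bound to a random state and then prepares that state with few $T$ gates. It says nothing about the structure of a given state of low rank.

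Two other measures, the \emph{stabiliser extent} and the \emph{stabiliser fidelity} \cite{BBC19}, are easy to bound for explicit states. It is therefore natural to ask what low rank implies about them. The difficulty is that the terms of a short sum can have huge coefficients and cancel almost entirely. It was shown in \cite{MT25} that the fidelity is bounded below by some function of the rank $r$. Using Barnes-Wall lattices, Kalra and Sinha \cite{KS25} obtained the bound $2^{-O(r\log r)}$. This gives a lower bound $\Omega(n/\log n)$ on the rank which remains valid for exponentially small overlap with the target.

The same difficulty appears in a classical question. The \emph{quadratic uncertainty principle} is the conjecture that the AND of $n$ bits needs exponentially many terms as a linear combination of functions $(-1)^{Q}$ with $Q$ quadratic over $\mathbb F_2$ \cite{FHH14,Wil18}. The Chevalley-Warning theorem gives a linear bound, and to our knowledge nothing superlinear was known.

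\medskip\noindent
\textbf{Contributions.~}
We replace the almost linear exponent in the relation between rank and fidelity by a square root, and we prove it for the extent, which is stronger. Throughout, logarithms are in base $2$ and
\[D(r):=8\sqrt{r\log(2r)}.\]

\begin{mainthm}
Every unit vector that is a linear combination of $r$ stabiliser states can be written as $\sum_j a_j\psi_j$, where the $\psi_j$ are stabiliser states and $\sum_j\abs{a_j}\le 2^{D(r)}$.
\end{mainthm}

The full statement, Theorem~\ref{thm:main}, also says that the $\psi_j$ stay close to the original states. It has the following consequences.
\begin{itemize}
\item For every non-stabiliser state $\psi$ there is $c>0$ such that no normalised combination of $cn^2/\log n$ stabiliser states has overlap more than $2^{-cn}$ with $\psi^{\otimes n}$, for $n$ large. This is a quadratic improvement on \cite{KS25}. For exact rank and for constant error it improves the logarithmic factors of \cite{MT24}.
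\item A non-zero combination of $r$ quadratic phases is non-zero on a fraction $2^{-O(\sqrt{r\log r})}$ of the cube. Hence AND needs $\Omega(n^2/\log n)$ of them.
\item The same bound holds for sign representations of the cubic form $\sum_ix_iy_iz_i$ by quadratic phases, with arbitrary real weights.
\end{itemize}
We do not obtain a superquadratic lower bound, and the exponential conjectures remain open.

The proof rests on a dichotomy. Either the given states fall into small, almost orthogonal clusters, and no large cancellation is possible. Or many of them lie in one small stabiliser code, and a single Pauli projection removes them all. The two halves have precedents. Removing terms by linear restrictions is a form of gate elimination, and clustering terms by the rank of their differences recalls the analysis of depth-three identities by Dvir and Shpilka \cite{DS07}. What is new here is their combination, and a way of choosing the projections so that the norms of the branches decay geometrically, independently of the coefficients.

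\medskip\noindent
\textbf{Structure of the paper.~}
Section~\ref{sec:sop} recalls the formalism and defines rank, extent and fidelity. Section~\ref{sec:codes} collects what we need about stabiliser codes. The main theorem is proved in Section~\ref{sec:main}. It is applied to the dyadic fragments in Section~\ref{sec:dyadic}, and to quadratic phases in Section~\ref{sec:quadratic}.

\section{Sums-Over-Paths}\label{sec:sop}

\subsection{The Morphisms}

We follow the conventions of \cite{Vil21,Vil24}. A morphism $t$ of $\SOP$ is given by a real scalar $s$, a phase polynomial $P$ and two tuples $\vec O,\vec I$ of boolean polynomials, all in the same variables $\vec y$. It denotes the linear map
\[\interp t=s\sum_{\vec y\in\{0,1\}^k}e^{2i\pi P(\vec y)}\ket{\vec O(\vec y)}\bra{\vec I(\vec y)}.\]
The dyadic fragment $\SOP[\frac1{2^\ell}]$ consists of the morphisms where $s$ is a power of $\sqrt2$ and $2^\ell P$ has integer coefficients. The case $\ell=1$ is the Toffoli-Hadamard fragment.

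Turning inputs into outputs, we associate with $t$ the vector
\[\ket t:=s\sum_{\vec y}e^{2i\pi P(\vec y)}\ket{\vec O(\vec y),\vec I(\vec y)}.\]
Its coordinates are the entries of $\interp t$, so linear relations between maps and between vectors are the same thing.

\subsection{The Clifford Fragment}

A \emph{Pauli operator} on $n$ qubits is an operator $\pm\sigma_1\otimes\dots\otimes\sigma_n$, where each $\sigma_i$ is the identity or one of the three Pauli matrices. A \emph{stabiliser group} is a group of commuting Pauli operators that does not contain $-I$. A \emph{stabiliser state} is a unit vector fixed by a stabiliser group of order $2^n$.

A morphism is \emph{Clifford} if $s$ is a power of $\sqrt2$, the polynomials in $\vec O$ and $\vec I$ are affine, and $P=\frac18P_0+\frac14P_1+\frac12P_2$, where $P_j$ has integer coefficients and degree at most $j$. Up to complex scalars, the non-zero vectors $\ket t$ with $t$ Clifford are exactly the stabiliser states \cite{DD03,Vil21}. We can thus work with stabiliser states from now on.

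\subsection{Sums of Clifford Morphisms}

\begin{defi}[\cite{BSS16,BBC19}]
Let $v$ be a unit vector. Consider all the ways of writing $v=\sum_ja_j\psi_j$ with $a_j\in\mathbb C$ and stabiliser states $\psi_j$.
\begin{itemize}
\item The \emph{rank} $\chi(v)$ is the least number of terms.
\item The \emph{extent} $\xi(v)$ is the least value of $\big(\sum_j\abs{a_j}\big)^2$.
\end{itemize}
The \emph{fidelity} $F(v)$ is the largest value of $\abs{\braket\psi v}^2$ over stabiliser states $\psi$.
\end{defi}

By the triangle inequality, any two unit vectors satisfy
\begin{equation}\label{eq:dual}
\abs{\braket fv}^2\le F(f)\,\xi(v).
\end{equation}
In particular $F(v)\ge1/\xi(v)$.

The obvious way to bound $\xi$ in terms of $\chi$ is to bound the coefficients of a given linearly independent decomposition. This cannot give less than an exponential.

\begin{exa}\label{ex:growth}
Let $x_0,\dots,x_\ell,y_0,\dots,y_{\ell-1}$ be the strings of weight one on $2\ell+1$ bits, and let $z_j:=x_{j+1}\oplus x_j\oplus y_j$. Consider the $3\ell+1$ vectors
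\[\ket{x_0},\qquad\ket{z_j},\qquad a_j:=\ket{x_j}-\ket{y_j},\qquad b_j:=\ket{x_{j+1}}-\ket{x_j}-\ket{y_j}+\ket{z_j}\qquad(0\le j<\ell).\]
Each has entries $\pm1$ on an affine space of dimension at most $2$, so it is a multiple of a stabiliser state. We have
\[\ket{x_{j+1}}=2\ket{x_j}+b_j-a_j-\ket{z_j}.\]
Our vectors therefore span the $3\ell+1$ basis vectors involved, and they are linearly independent. In the unique expansion of the unit vector $\ket{x_\ell}$, the coefficient of $\ket{x_0}$ is $2^\ell$.
\end{exa}

We will therefore have to replace the given states by others.

\section{Stabiliser Codes}\label{sec:codes}

\subsection{Codes and their Overlaps}

The \emph{code} of a stabiliser group $S$ on $n$ qubits is the space $C$ of vectors fixed by $S$. We use the following standard facts \cite[Section 10.5]{NC10}. The code determines the group, which we write $S_C$. If $\abs{S_C}=2^{n-k}$, then $C$ has dimension $2^k$ and has an orthonormal basis of stabiliser states. The orthogonal projector on $C$ is
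\[\Pi_C=\frac1{\abs{S_C}}\sum_{P\in S_C}P.\]
We call $k(C):=k$ the \emph{width} of $C$. A stabiliser state $\varphi$ spans a code of width $0$, whose group we write $S_\varphi$.

\begin{defi}
The \emph{join} $C\vee C'$ of two codes is the code of $S_C\cap S_{C'}$. It contains $C$ and $C'$.
\end{defi}

Two codes that are not almost orthogonal have a small join:

\begin{lem}\label{lem:overlap}
For any two codes, $\norm{\Pi_C\Pi_{C'}}^2\le2^{\,k(C)+k(C')-k(C\vee C')}$, where $\norm\cdot$ is the operator norm.
\end{lem}

\begin{proof}
For Pauli operators $P$ and $P'$, the trace of $PP'$ is $2^n$ if $P'=P$, is $-2^n$ if $P'=-P$, and is $0$ otherwise. Hence
\[\norm{\Pi_C\Pi_{C'}}^2\le\tr(\Pi_C\Pi_{C'}\Pi_C)=\tr(\Pi_C\Pi_{C'})\le\frac{2^n\abs{S_C\cap S_{C'}}}{\abs{S_C}\,\abs{S_{C'}}}=2^{\,k(C)+k(C')-k(C\vee C')}.\qedhere\]
\end{proof}

\subsection{A Distance between Stabiliser States}

\begin{defi}
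The \emph{distance} between two stabiliser states on $n$ qubits is
\[d(\varphi,\psi):=n-\log\abs{S_\varphi\cap S_\psi}.\]
For a non-empty finite set $X$ of stabiliser states, $d(\psi,X):=\min_{\varphi\in X}d(\psi,\varphi)$.
\end{defi}

\begin{lem}\label{lem:distance}
Let $\varphi,\psi,\theta$ be stabiliser states.
\begin{enumerate}
\item $d(\varphi,\theta)\le d(\varphi,\psi)+d(\psi,\theta)$.
\item $\abs{\braket\varphi\psi}^2\le2^{-d(\varphi,\psi)}$.
\item If $\varphi$ and $\psi$ lie in a code $C$, then $d(\varphi,\psi)\le k(C)$.
\item For a Pauli operator $P$, the vector $\frac{I+P}2\varphi$ is zero or a multiple of a stabiliser state at distance at most $1$ from $\varphi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The groups $S_\varphi\cap S_\psi$ and $S_\theta\cap S_\psi$ have index $2^{d(\varphi,\psi)}$ and $2^{d(\psi,\theta)}$ in $S_\psi$. The index of their intersection is at most the product of these, and this intersection is contained in $S_\varphi\cap S_\theta$.

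(2) This is Lemma~\ref{lem:overlap} for codes of width $0$.

(3) Every element of $S_C$ fixes $\varphi$ and $\psi$, so $S_C\subseteq S_\varphi\cap S_\psi$.

(4) If $P$ commutes with all of $S_\varphi$, then $P$ or $-P$ belongs to $S_\varphi$, and the vector is $\varphi$ or $0$. Otherwise the elements of $S_\varphi$ that commute with $P$ form a subgroup of index $2$. Together with $P$, this subgroup generates a stabiliser group of order $2^n$ that fixes the vector.
\end{proof}

\section{From Rank to Extent}\label{sec:main}

We fix the number of qubits. None of the bounds in this section depends on it.

\subsection{A Weighted Extent}

We charge each state in a decomposition according to its distance from a given set.

\begin{defi}
For a non-empty finite set $X$ of stabiliser states and any vector $v$, let
\[\norm v_X:=\min\Big\{\sum_j\abs{a_j}\,2^{d(\psi_j,X)/4}\ :\ v=\sum_ja_j\psi_j\text{ with stabiliser states }\psi_j\Big\}.\]
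\end{defi}

This is a norm, and $\xi(v)\le\norm v_X^2$ for unit $v$. The notation $\norm v$ always refers to the Euclidean norm.

\begin{lem}\label{lem:weighted}
Let $X$ and $Y$ be non-empty finite sets of stabiliser states.
\begin{enumerate}
\item If a code $C$ contains a state of $X$, then $\norm v_X\le2^{k(C)}\norm v$ for all $v\in C$.
\item If $d(\varphi,X)\le j$ for all $\varphi\in Y$, then $\norm v_X\le2^{j/4}\norm v_Y$ for all $v$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Expand $v$ in an orthonormal basis of $C$ made of stabiliser states. By Cauchy-Schwarz, the moduli of the coefficients add up to at most $2^{k(C)/2}\norm v$. By Lemma~\ref{lem:distance}(3), each weight is at most $2^{k(C)/4}$.

(2) By Lemma~\ref{lem:distance}(1), $d(\psi,X)\le d(\psi,Y)+j$ for every $\psi$.
\end{proof}

\subsection{Clustering}

The first step is the dichotomy described in the introduction.

\begin{lem}\label{lem:cluster}
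Let $X$ be a non-empty set of at most $r$ stabiliser states, let $w:=2\log(2r)$, and let $m>0$ be real. At least one of the following holds.
\begin{enumerate}
\item[(a)] Some code of width at most $2mw$ contains at least $m$ states of $X$.
\item[(b)] Every $v\in\spn X$ satisfies $\norm v_X\le2^{2mw}\norm v$.
\end{enumerate}
\end{lem}

\begin{proof}
If $m\le1$, the span of any state of $X$ satisfies (a). Assume $m>1$.

We maintain a partition of $X$ into blocks. Each block $A$ comes with a code $C_A\supseteq A$, with projector $\Pi_A$, such that
\begin{equation}\label{eq:invariant}
k(C_A)\le w\,(\abs A-1).
\end{equation}
We start from singletons, with codes of width $0$. If two distinct blocks satisfy $\norm{\Pi_A\Pi_B}>\frac1{2r}$, we merge them and take $C_A\vee C_B$ as the new code. By Lemma~\ref{lem:overlap},
\[k(C_A\vee C_B)\le k(C_A)+k(C_B)+2\log(2r)\le w\,(\abs A+\abs B-1),\]
so \eqref{eq:invariant} is preserved. We stop when a block has at least $m$ elements, or when no merge is possible.

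In the first case, that block is the union of two blocks with fewer than $m$ elements each. By \eqref{eq:invariant} its code has width at most $2mw$, and (a) holds.

In the second case, all codes have width at most $mw$, and $\norm{\Pi_A\Pi_B}\le\frac1{2r}$ whenever $A\ne B$. Write $v\in\spn X$ as $\sum_Av_A$ with $v_A\in C_A$. There are at most $r$ blocks, so
\[\norm v^2\ \ge\ \sum_A\norm{v_A}^2-\frac1{2r}\Big(\sum_A\norm{v_A}\Big)^2\ \ge\ \frac1{2r}\Big(\sum_A\norm{v_A}\Big)^2.\]
With Lemma~\ref{lem:weighted}(1), this gives
\[\norm v_X\le2^{mw}\sum_A\norm{v_A}\le2^{mw}\sqrt{2r}\,\norm v.\]
Since $\sqrt{2r}=2^{w/4}\le2^{mw}$, (b) holds.
\end{proof}

\subsection{Peeling Off a Code}

In case (a), we want to remove all the states that lie in the code $C$. The projector $I-\Pi_C$ removes them, but it does not send the other states to stabiliser states. We split its action into products of Pauli projectors, which do. The next lemma shows that the pieces can be given geometrically decreasing norms.

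\begin{lem}\label{lem:peel}
Let $C$ be a code and $v$ any vector. There are $t\ge0$ and $P_1,\dots,P_t\in S_C$ such that the operators
\[T_j:=\frac{I-P_j}2\prod_{i<j}\frac{I+P_i}2\qquad(1\le j\le t)\]
vanish on $C$ and satisfy
\[v=\Pi_Cv+\sum_{j=1}^tT_jv,\qquad\norm{T_jv}\le2^{-(j-1)/2}\norm v.\]
\end{lem}

\begin{proof}
Let $u_0:=v-\Pi_Cv$. Suppose that $u_{j-1}$ has been defined, is orthogonal to $C$ and is non-zero. For $P$ uniformly distributed in $S_C$,
\[\E_P\Big\lVert\frac{I+P}2u_{j-1}\Big\rVert^2=\frac{\norm{u_{j-1}}^2+\bra{u_{j-1}}\Pi_C\ket{u_{j-1}}}2=\frac{\norm{u_{j-1}}^2}2.\]
We can thus choose $P_j\in S_C$ such that $u_j:=\frac{I+P_j}2u_{j-1}$ satisfies $\norm{u_j}^2\le\frac12\norm{u_{j-1}}^2$. As $P_j$ commutes with $\Pi_C$, the vector $u_j$ is again orthogonal to $C$.

The operators $P_1,\dots,P_{j-1}$ fix $u_{j-1}$, whereas $P_j$ does not. The $P_j$ are therefore distinct, and the process ends with $u_t=0$ for some $t$.

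Each $T_j$ vanishes on $C$, because all the $P_i$ act on $C$ as the identity. Hence
\[T_jv=T_ju_0=\frac{I-P_j}2u_{j-1}=u_{j-1}-u_j.\]
These vectors add up to $u_0$, and $\norm{T_jv}\le\norm{u_{j-1}}\le2^{-(j-1)/2}\norm v$.
\end{proof}

\subsection{The Main Theorem}

\begin{thm}\label{thm:main}
Let $X$ be a non-empty set of at most $r$ stabiliser states. Every $v\in\spn X$ satisfies
\[\norm v_X\le2^{D(r)}\norm v,\qquad\text{where }D(r)=8\sqrt{r\log(2r)}.\]
\end{thm}

\begin{proof}
Fix $r$, $w=2\log(2r)$ and $m>0$. We prove by induction on $\abs X$ that, whenever $1\le\abs X\le r$ and $v\in\spn X$,
\begin{equation}\label{eq:induction}
\norm v_X\le B\,\norm v,\qquad\text{where }B:=2^{1+2mw}\cdot8^{\abs X/m}.
\end{equation}
In case (b) of Lemma~\ref{lem:cluster} there is nothing more to prove. In case (a), let $C$ be a code of width at most $2mw$ that contains at least $m$ states of $X$. Apply Lemma~\ref{lem:peel} to $C$ and $v$.

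Since $\abs X\ge m$, we have $2^{2mw}\le B/16$. Lemma~\ref{lem:weighted}(1) then gives
\[\norm{\Pi_Cv}_X\le\frac B{16}\norm v.\]

Now fix $j$, and let $X_j$ be the set obtained by normalising the non-zero vectors $T_j\varphi$ with $\varphi\in X$. The operator $T_j$ is a product of $j$ Pauli projectors. By Lemma~\ref{lem:distance}(4) and (1), the elements of $X_j$ are stabiliser states at distance at most $j$ from $X$. As $T_j$ vanishes on $C$, we have $\abs{X_j}\le\abs X-m$. Moreover $T_jv\in\spn X_j$.

If $X_j$ is empty, then $T_jv=0$. Otherwise we apply Lemma~\ref{lem:weighted}(2), the induction hypothesis and Lemma~\ref{lem:peel}, in this order:
\[\norm{T_jv}_X\le2^{j/4}\norm{T_jv}_{X_j}\le2^{j/4}\,\frac B8\,\norm{T_jv}\le\frac B8\,\sqrt2\;2^{-j/4}\norm v.\]
Since $\sum_{j\ge1}\sqrt2\,2^{-j/4}=\sqrt2/(2^{1/4}-1)<15/2$, we obtain
\[\norm v_X\le\Big(\frac B{16}+\frac{15B}{16}\Big)\norm v=B\,\norm v.\]
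This proves \eqref{eq:induction}.

It remains to choose $m:=\sqrt{3r/(2w)}$. Then
\[\log B\le1+2mw+\frac{3r}m=1+2\sqrt{12\,r\log(2r)}\le8\sqrt{r\log(2r)},\]
where we used $2\sqrt{12}<7$ and $r\log(2r)\ge1$.
\end{proof}

Together with \eqref{eq:dual}, this gives the announced relation between the three measures.

\begin{cor}\label{cor:extent}
Let $v$ be a unit vector with $\chi(v)\le r$. Then $\xi(v)\le4^{D(r)}$ and $F(v)\ge4^{-D(r)}$. For every unit vector $f$,
\[\abs{\braket fv}\le2^{D(r)}\sqrt{F(f)}.\]
\end{cor}

The weights give more. No amount of cancellation can carry a short sum far from its own terms:

\begin{cor}\label{cor:far}
Let $X$ be a non-empty set of at most $r$ stabiliser states, and let $v\in\spn X$. Every stabiliser state $\varphi$ satisfies
\[\abs{\braket\varphi v}\le2^{D(r)-d(\varphi,X)/4}\,\norm v.\]
\end{cor}

\begin{proof}
By Lemma~\ref{lem:distance}(2) and (1), every stabiliser state $\psi$ satisfies
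\[\abs{\braket\varphi\psi}\le2^{-d(\varphi,\psi)/4}\le2^{-d(\varphi,X)/4}\;2^{d(\psi,X)/4}.\]
Summing over an optimal decomposition of $v$ gives $\abs{\braket\varphi v}\le2^{-d(\varphi,X)/4}\norm v_X$. We conclude by Theorem~\ref{thm:main}.
\end{proof}

\section{Lower Bounds for the Dyadic Fragments}\label{sec:dyadic}

To apply Corollary~\ref{cor:extent} we need vectors of exponentially small fidelity. For a unit vector $f$ on $k$ qubits, let
\[\mu(f):=\frac1{2^k}\sum_P\bra fP\ket f^4,\]
where $P$ ranges over the $4^k$ Pauli operators with sign $+$. The quantity $-\log\mu$ is the stabiliser R\'enyi entropy of \cite{LOH22}. The following properties are known \cite{LOH22,HP23}, and we include their short proof.

\begin{lem}\label{lem:mu}
We have $\mu(f\otimes g)=\mu(f)\mu(g)$ and $F(f)\le\mu(f)^{1/4}$. If $f$ is not a stabiliser state, then $\mu(f)<1$.
\end{lem}

\begin{proof}
Multiplicativity is clear from the definition. For a stabiliser state $\varphi$, Jensen's inequality gives
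\[\abs{\braket\varphi f}^2=\frac1{2^k}\sum_{P\in S_\varphi}\bra fP\ket f\le\Big(\frac1{2^k}\sum_{P\in S_\varphi}\bra fP\ket f^4\Big)^{1/4}\le\mu(f)^{1/4}.\]
Finally, $\sum_P\bra fP\ket f^2=2^k$ and each summand is at most $1$, so $\mu(f)\le1$. In case of equality each summand is $0$ or $1$. Then $f$ is an eigenvector of $2^k$ Pauli operators with sign $+$, which makes it a stabiliser state.
\end{proof}

\begin{thm}\label{thm:powers}
Let $\psi$ be a unit vector that is not a stabiliser state. Every unit vector $v$ with $\chi(v)\le r$ satisfies
\[\abs{\braket{\psi^{\otimes n}}v}\le2^{D(r)}\,\mu(\psi)^{n/8}.\]
Consequently there is $c>0$ such that, for all large $n$,
\[\chi(v)\le\frac{c\,n^2}{\log n}\quad\Longrightarrow\quad\abs{\braket{\psi^{\otimes n}}v}\le2^{-cn}.\]
In particular $\chi(\psi^{\otimes n})=\Omega(n^2/\log n)$.
\end{thm}

\begin{proof}
The first inequality combines Corollary~\ref{cor:extent} and Lemma~\ref{lem:mu}. If $r\le cn^2/\log n$ and $n$ is large, then $\log(2r)\le3\log n$, so $D(r)\le8\sqrt{3c}\,n$. It suffices to choose $c$ with $8\sqrt{3c}+c\le\frac18\log(1/\mu(\psi))$, which is possible as $\mu(\psi)<1$.
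\end{proof}

Up to the order of the qubits, $\ket{t^{\otimes n}}$ equals $\ket t^{\otimes n}$. In terms of morphisms we therefore get:

\begin{cor}
Let $t$ be an $\SOP$-morphism such that $\interp t$ is not a scalar multiple of the interpretation of a Clifford morphism. Any expression of $\interp{t^{\otimes n}}$ as a linear combination of interpretations of Clifford morphisms has $\Omega(n^2/\log n)$ terms.
\end{cor}

\begin{exa}\label{ex:ccz}
In the Toffoli-Hadamard fragment, take
\[\psi=\frac1{\sqrt8}\sum_{x,y,z}(-1)^{xyz}\ket{x,y,z}.\]
Among the diagonal Pauli operators, only the identity has non-zero expectation. The derivative of $xyz$ in each of the $7$ non-zero directions is a quadratic function of rank $2$, which gives four expectations of modulus $\frac12$. Hence $\mu(\psi)=\frac18\big(1+\frac{28}{16}\big)=\frac{11}{32}$.

In the higher dyadic fragments, take $\psi=\frac1{\sqrt2}(\ket0+e^{i\theta}\ket1)$ with $\theta=\pi/2^\ell$ and $\ell\ge2$. Then $\mu(\psi)=\frac12(1+\cos^4\theta+\sin^4\theta)<1$. For the $T$ state, where $\ell=2$, this is $\frac34$.
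\end{exa}

\begin{rem}
States on $n$ qubits with fidelity at least $1/\operatorname{poly}(n)$ can be distinguished efficiently from Haar-random states \cite{GIKL23}. By Corollary~\ref{cor:extent}, this covers all states of rank $O(\log^2n/\log\log n)$. Such states therefore cannot be pseudorandom.
\end{rem}

\section{Sums of Quadratic Phases}\label{sec:quadratic}

A \emph{quadratic phase} is a function $x\mapsto(-1)^{Q(x)}$ on $\mathbb F_2^n$, where $Q$ has degree at most $2$. The vector
\[\varphi_Q:=2^{-n/2}\sum_x(-1)^{Q(x)}\ket x\]
is a stabiliser state. The AND function is itself the coordinate vector of a stabiliser state, so fidelity tells us nothing about it. This is where the weights in Theorem~\ref{thm:main} are needed.

\subsection{The Uncertainty Principle}

\begin{lem}\label{lem:point}
Let $G:\mathbb F_2^n\to\mathbb C$ be a linear combination of at most $r$ quadratic phases. For every $x_0$,
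\[\abs{G(x_0)}^2\le2^{2D(r)-n/2}\sum_x\abs{G(x)}^2.\]
\end{lem}

\begin{proof}
A Pauli operator that fixes $\ket{x_0}$ is diagonal. The only diagonal Pauli operator that fixes a vector with no zero coordinate is the identity. Hence $d(\ket{x_0},\varphi_Q)=n$ for every $Q$. Apply Corollary~\ref{cor:far} to $\varphi=\ket{x_0}$ and $v=\sum_xG(x)\ket x$.
\end{proof}

\begin{thm}\label{thm:and}
If the AND of $n$ bits is a linear combination of $r$ quadratic phases with complex coefficients, then
\[r\log(2r)\ge\frac{n^2}{1024}.\]
In particular $r=\Omega(n^2/\log n)$.
\end{thm}

\begin{proof}
Lemma~\ref{lem:point} at the point $x_0=(1,\dots,1)$ gives $D(r)\ge n/4$.
\end{proof}

Restricting to affine subspaces removes the dependence on $n$.

\begin{thm}\label{thm:nikolskii}
Let $G:\mathbb F_2^n\to\mathbb C$ be a linear combination of at most $r$ quadratic phases. Then
\[\max_x\abs{G(x)}^2\le2^{4D(r)+3}\;\E_x\abs{G(x)}^2.\]
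In particular, if $G\ne0$, it is non-zero on a fraction at least $2^{-4D(r)-3}$ of $\mathbb F_2^n$.
\end{thm}

\begin{proof}
Let $k:=\lceil4D(r)\rceil+2$, so that $k\le4D(r)+3$. If $n\le k$ the inequality is trivial, so assume $n>k$.

Fix $x_0$, and let $A$ be an affine subspace of dimension $k$ through $x_0$. In affine coordinates, the restriction of $G$ to $A$ is again a combination of at most $r$ quadratic phases. Lemma~\ref{lem:point} gives $\abs{G(x_0)}^2\le\frac12\sum_{x\in A}\abs{G(x)}^2$, that is,
\[\abs{G(x_0)}^2\le\sum_{x\in A\setminus\{x_0\}}\abs{G(x)}^2.\]
Now choose $A$ uniformly at random. Each $x\ne x_0$ belongs to $A$ with probability $\frac{2^k-1}{2^n-1}\le2^{k-n}$. Taking expectations, $\abs{G(x_0)}^2\le2^k\,\E_x\abs{G(x)}^2$.

The last claim holds because $\E\abs G^2$ is at most $\max\abs G^2$ times the density of the support.
\end{proof}

\subsection{Threshold Representations}

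The last two sections together also bound sign representations, with no assumption on the weights.

\begin{thm}\label{thm:threshold}
Let $f:\mathbb F_2^n\to\{\pm1\}$ and $\ket f:=2^{-n/2}\sum_xf(x)\ket x$. Suppose that $G$ is a real linear combination of $r$ quadratic phases with $f(x)G(x)>0$ for all $x$. Then
\[F(\ket f)\ge2^{-6D(r)-3}.\]
In particular, the function $(-1)^{x_1y_1z_1+\dots+x_ky_kz_k}$ requires $r=\Omega(k^2/\log k)$.
\end{thm}

\begin{proof}
Scale $G$ so that $\E\,G^2=1$. Then $v:=2^{-n/2}\sum_xG(x)\ket x$ is a unit vector of rank at most $r$. By Theorem~\ref{thm:nikolskii},
\[\braket fv=\E\abs G\ge\frac{\E\,G^2}{\max\abs G}\ge2^{-2D(r)-3/2}.\]
By Corollary~\ref{cor:extent}, $\braket fv\le2^{D(r)}\sqrt{F(\ket f)}$. The first claim follows by comparing the two bounds. For the cubic form, Lemma~\ref{lem:mu} and Example~\ref{ex:ccz} give $F(\ket f)\le(11/32)^{k/4}$, so $D(r)=\Omega(k)$.
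\end{proof}

\section{Conclusion and Discussion}

We have shown that a sum of $r$ Clifford terms, however large its coefficients, can be rewritten as a sum of nearby Clifford terms whose total weight is $2^{O(\sqrt{r\log r})}$ times its norm. Any exponential bound on the fidelity of a family of states thus becomes a near-quadratic bound on its rank, exact or approximate. This applies to the tensor powers of every non-Clifford morphism of the dyadic fragments. Keeping track of distances gives the same bound for the quadratic uncertainty principle.

The main question left open is whether the square root can be lowered. A bound $\xi\le2^{O(\chi^\alpha)}$ with $\alpha<\frac12$ would give a superquadratic lower bound on the rank of the $T$ states. A bound $\xi\le\chi^{O(1)}$ would give an exponential one, and we know of no counterexample to it. In our proof the square root comes from a balance between two costs: a code that holds $m$ of the states has width $O(m\log r)$, and removing it costs a constant factor. Going further seems to require a way of certifying that a long chain of neighbouring stabiliser states is harmless without removing its states.

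The proof is also existential, since the Pauli operators of Lemma~\ref{lem:peel} depend on the vector. It would be useful to turn it into a procedure on $\SOP$ terms, which would rebalance a badly conditioned sum of Clifford morphisms before it is passed to a sampling-based simulator.

\begin{thebibliography}{BBC{$^+$}19}

\bibitem[Amy19]{Amy19} M.~Amy. Towards large-scale functional verification of universal quantum circuits. In \emph{QPL 2018}, EPTCS 287, 2019.

\bibitem[AS25]{AS25} M.~Amy and L.~S.~Stinchcombe. Polynomial-time classical simulation of hidden shift circuits via confluent rewriting of symbolic sums. \emph{Quantum}, 2025. arXiv:2408.02778.

\bibitem[BBC{$^+$}19]{BBC19} S.~Bravyi, D.~Browne, P.~Calpin, E.~Campbell, D.~Gosset, and M.~Howard. Simulation of quantum circuits by low-rank stabilizer decompositions. \emph{Quantum}, 3:181, 2019.

\bibitem[BG16]{BG16} S.~Bravyi and D.~Gosset. Improved classical simulation of quantum circuits dominated by Clifford gates. \emph{Physical Review Letters}, 116:250501, 2016.

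\bibitem[BSS16]{BSS16} S.~Bravyi, G.~Smith, and J.~A.~Smolin. Trading classical and quantum computational resources. \emph{Physical Review X}, 6:021043, 2016.

\bibitem[DD03]{DD03} J.~Dehaene and B.~De~Moor. Clifford group, stabilizer states, and linear and quadratic operations over GF(2). \emph{Physical Review A}, 68:042318, 2003.

\bibitem[DS07]{DS07} Z.~Dvir and A.~Shpilka. Locally decodable codes with two queries and polynomial identity testing for depth 3 circuits. \emph{SIAM Journal on Computing}, 36(5), 2007.

\bibitem[FHH{$^+$}14]{FHH14} Y.~Filmus, H.~Hatami, S.~Heilman, E.~Mossel, R.~O'Donnell, S.~Sachdeva, A.~Wan, and K.~Wimmer. Real analysis in computer science: a collection of open problems. Simons Institute, 2014.

\bibitem[GIKL23]{GIKL23} S.~Grewal, V.~Iyer, W.~Kretschmer, and D.~Liang. Low-stabilizer-complexity quantum states are not pseudorandom. In \emph{ITCS}, 2023.

\bibitem[HP23]{HP23} T.~Haug and L.~Piroli. Stabilizer entropies and nonstabilizerness monotones. \emph{Quantum}, 7:1092, 2023.

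\bibitem[KS25]{KS25} A.~R.~Kalra and P.~Sinha. Stabilizer ranks, Barnes Wall lattices and magic monotones. arXiv preprint, 2025.

\bibitem[KWV22]{KWV22} A.~Kissinger, J.~van~de~Wetering, and R.~Vilmart. Classical simulation of quantum circuits with partial and graphical stabiliser decompositions. In \emph{TQC}, 2022.

\bibitem[Lab22]{Lab22} F.~Labib. Stabilizer rank and higher-order Fourier analysis. \emph{Quantum}, 6:645, 2022.

\bibitem[LOH22]{LOH22} L.~Leone, S.~F.~E.~Oliviero, and A.~Hamma. Stabilizer R\'enyi entropy. \emph{Physical Review Letters}, 128:050402, 2022.

\bibitem[LS22]{LS22} B.~Lovitz and V.~Steffan. New techniques for bounding stabilizer rank. \emph{Quantum}, 6:692, 2022.

\bibitem[MT24]{MT24} S.~Mehraban and M.~Tahmasbi. Quadratic lower bounds on the approximate stabilizer rank: a probabilistic approach. In \emph{STOC}, 2024.

\bibitem[MT25]{MT25} S.~Mehraban and M.~Tahmasbi. Improved bounds for testing low stabilizer complexity states. In \emph{STOC}, 2025.

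\bibitem[NC10]{NC10} M.~A.~Nielsen and I.~L.~Chuang. \emph{Quantum Computation and Quantum Information}. Cambridge University Press, 2010.

\bibitem[PSV22]{PSV22} S.~Peleg, A.~Shpilka, and B.~L.~Volk. Lower bounds on stabilizer rank. \emph{Quantum}, 6:652, 2022.

\bibitem[QPG21]{QPG21} H.~Qassim, H.~Pashayan, and D.~Gosset. Improved upper bounds on the stabilizer rank of magic states. \emph{Quantum}, 5:606, 2021.

\bibitem[Vil21]{Vil21} R.~Vilmart. The structure of sum-over-paths, its consequences, and completeness for Clifford. In \emph{FoSSaCS}, 2021.

\bibitem[Vil24]{Vil24} R.~Vilmart. Rewriting and completeness of sum-over-paths in dyadic fragments of quantum computing. \emph{Logical Methods in Computer Science}, 20(1):20, 2024.

\bibitem[Wil18]{Wil18} R.~R.~Williams. Limits on representing Boolean functions by linear combinations of simple functions: thresholds, ReLUs, and low-degree polynomials. In \emph{CCC}, 2018.

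\end{thebibliography}

\end{document}
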